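\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,indentfirst}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\title{A Tits alternative for groups of interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
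\newcommand{\BB}{\mathscr{B}}
\newcommand{\JJ}{\mathscr{J}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\maketitle

\begin{abstract}
We prove that a finitely generated group of interval exchange transformations either is virtually abelian or contains an infinite locally finite subgroup. Hence every torsion-free finitely generated group of interval exchanges is virtually abelian. We also show that a group of interval exchanges satisfying a law is amenable. For every $d$, these results apply to the topological full groups of a family of minimal free actions of $\mathbf{Z}^d$. The main tool is an analogue, for measure preserving actions, of Jordan's theorem on primitive permutation groups.
\end{abstract}

\section{Introduction}

\noindent The \emph{topological full group} $[[G\acts\Omega]]$ of an action on a Cantor space consists of the homeomorphisms that agree locally with elements of $G$. An \emph{interval exchange transformation} is a bijection of $[0,1)$ that is a translation on each piece of a finite partition into intervals $[a,b)$. These transformations form a group, denoted by $\IET$. It is a directed union of topological full groups of minimal free actions of finitely generated abelian groups, and $\mathbf{Z}^d$ occurs among the acting groups for every $d$ (see \cite{CJN20} and Section \ref{sec:prelim}).

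Juschenko and Monod \cite{JM13} showed that minimal actions of $\mathbf{Z}$ have amenable topological full groups, while Elek and Monod \cite{EM13} found a free subgroup for a minimal action of $\mathbf{Z}^2$. Sz\H{o}ke \cite{Sz} extended these two results to an alternative for the acting group: either it is virtually cyclic and all its minimal actions have amenable full groups, or one of these full groups contains a free group. The theorem of Tits on linear groups has a different shape. It fixes the ambient group and gives a dichotomy for all of its finitely generated subgroups.

For $\IET$, such a dichotomy has been approached from two sides. The first is Katok's question whether $\IET$ contains a non-abelian free group. Dahmani, Fujiwara and Guirardel \cite{DFG13} found a relation for topologically generic pairs, under a condition on the permutations, and Gou\"ezel \cite{Gou26} found one for almost every pair. Juschenko, Matte Bon, Monod and de la Salle \cite{JMMS18} proved amenability when the translations have rank at most two modulo $\mathbf{Z}$. The second approach restricts the algebraic type of the subgroup. The main result here, and the one closest to ours, is that finitely generated torsion-free \emph{solvable} subgroups of $\IET$ are virtually abelian \cite{DFG20}.

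The aim of this paper is a dichotomy with no assumption on the parameters, on the rank or on the algebraic type. It turns out that a subgroup can only fail to be virtually abelian by having a large amount of torsion.

\begin{thm}\label{thm:A}
Let $G$ be a finitely generated subgroup of $\IET$. Then either $G$ is virtually abelian, or $G$ contains an infinite locally finite subgroup.
\end{thm}

The torsion comes from the next theorem.

\begin{thm}\label{thm:B}
Let $G\leq\IET$ be finitely generated, and assume that all orbits of all finite index subgroups of $G$ are dense. Then either all point stabilizers in $G$ are locally finite, or for every $m\geq 5$ the group $G$ has an infinite locally finite subgroup that maps onto $\Alt(m)$.
\end{thm}

\begin{cor}\label{cor:C}
A finitely generated group without infinite locally finite subgroups embeds in $\IET$ if and only if it is virtually abelian. This applies to all finitely generated torsion-free groups, and to finitely generated linear groups in characteristic zero.
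\end{cor}

\begin{cor}\label{cor:D}
A subgroup of $\IET$ is amenable or has every finite group as a subquotient. In particular, a subgroup of $\IET$ satisfying a non-trivial law is amenable.
\end{cor}

\begin{remark} We comment on the statements and on the origin of the methods.
\begin{itemize}[nolistsep]
\item The two cases of Theorem \ref{thm:A} exclude each other. The second one already occurs for the lamplighter groups $(\mathbf{Z}/2\mathbf{Z})\wr\mathbf{Z}^d$, which embed in $\IET$ \cite{DFG20}.
\item Free groups, the subject of Katok's question, are one of the classes excluded by Corollary \ref{cor:C}. For them it is enough to find a relation. For a general group a relation gives no information, and we have to construct elements that have finite order and are not the identity.
\item We do not classify the groups in the first case of Theorem \ref{thm:B}. Our proof also does not extend to exchanges of rectangles, because it needs the finiteness of the number of ergodic measures.
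\item Section \ref{sec:jordan} is modelled on the theory of Jordan sets in permutation groups, and obtaining a $3$-cycle as a commutator is classical \cite{DM96}. Commutators are used to shrink supports that are already small in \cite{DFG13} and \cite{ACTT}. The idea of iterating them until the support is forced to be empty appears in \cite{Gou26}, under Diophantine and unique ergodicity assumptions. To keep such commutators non-trivial we use the perfectness of $\Alt(m)$, as in \cite{Bar89}.
\end{itemize}
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\begin{notation}
For a bijection $g$, we write $\Fix(g)$ for the set of its fixed points and $\supp(g)$ for the complement of this set. Our convention is $[g,h]=ghg^{-1}h^{-1}$.
\end{notation}

\begin{lemma}\label{le:comm}
Let $g,h$ be permutations of a set.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item If $D=\supp(g)\cap\supp(h)$, then $\supp([g,h])\subseteq D\cup gD\cup hD$.
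\item Let $x\in D$. If $h$ fixes $g^{\pm1}x$ and $g$ fixes $h^{\pm1}x$, then $x$, $gx$, $hx$ are distinct and $[g,h]$ permutes them cyclically.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\notin D\cup gD\cup hD$. If $y\in\supp(g)$, then $h$ fixes $y$ and $g^{-1}y$, so $[g,h]y=y$. The case $y\in\supp(h)$ is similar, and the remaining case is clear. In (ii) we have $gx\neq hx$, since $h$ fixes only the first of these points. Direct evaluation gives $x\mapsto gx\mapsto hx\mapsto x$.
\end{proof}

\subsection*{Interval exchanges and full groups}

Let $\Lambda\leq\mathbf{R}$ be a finitely generated dense subgroup containing $1$. Let $\IET(\Lambda)$ be the group of interval exchanges whose discontinuities and translation lengths lie in $\Lambda$. Every finitely generated subgroup of $\IET$ is contained in such a group.

In $[0,1]$, replace each $\lambda\in\Lambda\cap(0,1)$ by two points $\lambda^-<\lambda^+$. With the order topology this gives a Cantor space $\Omega$, and we regard $[0,1)$ as a dense subset by identifying $\lambda$ with $\lambda^+$. Rotations define a minimal free action of $\Lambda/\mathbf{Z}$ on $\Omega$, and
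\[\IET(\Lambda)=[[\Lambda/\mathbf{Z}\acts\Omega]].\]
From now on, subgroups of $\IET(\Lambda)$ act on $\Omega$. The support of each element is clopen.

We call an action \emph{totally minimal} if every finite index subgroup acts minimally. We write $\Fin(G)$ for the set of points with finite $G$-orbit. The first part of the following theorem is due to Imanishi \cite{Ima79}, and the second to Dahmani, Fujiwara and Guirardel. Both can be found in \cite{DFG20}, where totally minimal components are called unfragmentable.

\begin{theorem}\label{thm:imanishi}
Let $G\leq\IET(\Lambda)$ be finitely generated.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item The set $\Fin(G)$ is clopen, and $G$ acts on it through a finite quotient. Its complement is a disjoint union of finitely many invariant clopen sets on which $G$ acts minimally, called the \emph{minimal components} of $G$.
\item Some finite index subgroup of $G$ is trivial on $\Fin(G)$ and totally minimal on each of its own minimal components.
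\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{DFG20} this is stated on $[0,1)$, with finite unions of intervals in place of clopen sets. The endpoints of a minimal component lie in $\Lambda$. Otherwise all elements of $G$ would be continuous at such an endpoint, so its orbit would consist of endpoints, and all nearby orbits would be finite. The orbits of the points $\lambda^-$ are covered by applying the theorem to the mirror image of $G$.
\end{remark}

\begin{lemma}\label{le:growth}
Let $G\leq\IET(\Lambda)$ be finitely generated and let $Y\subseteq\Omega$ be clopen. There is a polynomial $b$ such that the following hold for every $n$.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item Each point has at most $b(n)$ images under elements of word length at most $n$.
\item There is a subset of $Y$ with at most $b(n)$ points such that every element of word length at most $n$ fixing these points is trivial on $Y$.
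\end{enumerate}
\end{lemma}

\begin{proof}
The translation lengths and discontinuities of these elements, together with the endpoints of the intervals forming $Y$, lie in a ball of radius $O(n)$ in the abelian group $\Lambda$. This gives (i). For (ii), take the points $\lambda^+\in Y$ with $\lambda$ in this ball.
\end{proof}

The next two lemmas use known arguments. The first goes back to the case of a single transformation \cite{Kea75}, and the second uses the entropy method of \cite{Kai88}. Ergodic measures are always probability measures.

\begin{lemma}\label{le:measures}
A finitely generated group $G\leq\IET(\Lambda)$ has only finitely many ergodic measures on each minimal component $C$. They are non-atomic and have support $C$.
\end{lemma}

\begin{proof}
The second sentence follows from minimality. Let $\Delta\subset[0,1]$ be the finite set of endpoints of the following intervals: those forming $C$, the continuity intervals of the generators, and the images of the latter. Let $\nu$ be a linear combination of invariant measures on $C$, and let $F$ be its distribution function, which is continuous on $[0,1]$.

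Suppose that $F$ vanishes on $\Delta$. If a generator translates its continuity interval $[a,b)$ by $\tau$, then $F(t+\tau)-F(a+\tau)=F(t)-F(a)$ for $t\in[a,b)$. So $F$ is $G$-invariant. By minimality it vanishes on $C$, and $\nu=0$. As distinct ergodic measures are linearly independent, there are at most $|\Delta|$ of them.
\end{proof}

\begin{lemma}\label{le:average}
Let $G\leq\IET(\Lambda)$ be finitely generated, let $Y$ be a non-empty closed invariant set, and let $A$ be clopen. Assume that $\nu(A)<\theta$ for every invariant probability measure $\nu$ on $Y$. Then there is a random element $u\in G$, taking finitely many values, such that $\mathbf{P}(uy\in A)<\theta$ for every $y\in Y$.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set $S$, and let $p_k^y$ be the distribution after $k$ steps of the simple random walk started at $y$. If the statement fails, there are points $y_n\in Y$ with $\frac1n\sum_{k<n}p_k^{y_n}(A)\geq\theta$. A limit point of these averages is a stationary measure $\nu$ with $\nu(A)\geq\theta$. It is enough to show that $\nu$ is invariant.

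The measure $p_{k+1}^y$ is the average of the measures $sp_k^y$, $s\in S$. Writing $H$ for entropy and $D$ for relative entropy, Pinsker's inequality gives
\[H(p_{k+1}^y)-H(p_k^y)=\frac1{|S|}\sum_{s\in S}D(sp_k^y\,\|\,p_{k+1}^y)\geq\frac1{2|S|}\sum_{s\in S}\|sp_k^y-p_{k+1}^y\|^2.\]
We integrate over $y$, use $\int p_k^y\,d\nu(y)=\nu$, and sum over $k<n$. By Lemma \ref{le:growth},
\[\log b(n)\geq\frac n{2|S|}\sum_{s\in S}\|s\nu-\nu\|^2\quad\text{for all }n.\]
Hence $s\nu=\nu$ for all $s\in S$.
\end{proof}

\subsection*{Weak mixing}

For a measure preserving action of a group $G$ on a standard probability space $(X,\mu)$, the following conditions are equivalent (see \cite{KL16}, Chapter 2).
\begin{itemize}[nolistsep]
\item The diagonal action on $X\times X$ is ergodic.
\item Every finite dimensional invariant subspace of $L^2(X)$ consists of constants.
\item Given finitely many sets and $\eps>0$, there is $g\in G$ with $|\mu(gA\cap B)-\mu(A)\mu(B)|<\eps$ for all $A,B$ among these sets.
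\end{itemize}
Such an action is \emph{weakly mixing}. By the second condition, this property passes to finite index subgroups.

\section{Jordan sets}\label{sec:jordan}

In this section $G$ is a group of measure preserving transformations of a standard probability space $(X,\mu)$, and null sets are ignored. The distance between two sets is the measure of their symmetric difference. For $A\subseteq X$, let $G_A$ be the subgroup of elements whose support is contained in $A$.

\begin{definition}
A set $A$ of positive measure is a \emph{Jordan set} of $G$ if the action of $G_A$ on $A$ is weakly mixing. Two sets \emph{overlap} if their intersection has positive measure.
\end{definition}

Translates of Jordan sets are Jordan sets. Our goal is to show that a single proper Jordan set makes a weakly mixing group almost transitive on sets, and forces it to have elements of small support.

\subsection{Unions and absorption}

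\begin{lemma}\label{le:union}
The union of two overlapping Jordan sets is a Jordan set.
\end{lemma}

\begin{proof}
Let $E_A$ be the orthogonal projection on $L^2(X)$ that replaces a function by its average on $A$ and leaves it unchanged elsewhere. Then $A$ is a Jordan set if and only if $E_A$ lies in the weak operator closure of $G_A$. If $A$ and $B$ are Jordan sets, the closure of $G_{A\cup B}$ is a semigroup containing $E_A$ and $E_B$. By von Neumann's theorem on alternating projections, $(E_AE_B)^n$ converges to the projection onto the intersection of the two ranges. When $A$ and $B$ overlap, this projection is $E_{A\cup B}$.
\end{proof}

\begin{lemma}\label{le:absorb}
Let $A,B$ be overlapping Jordan sets with $\mu(A)\leq\mu(B)$. There are elements $v_0=1,v_1,v_2,\dots$ of $G_{A\cup B}$ such that $v_{n+1}v_n^{-1}$ is supported in $v_nA\cup B$, and $d_n=\mu(v_nA\setminus B)$ decreases to $0$. If $d_0>0$, we can have $d_n>0$ for all $n$.
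\end{lemma}

\begin{proof}
Suppose that $v_n$ is defined and $d_n\leq d_0$. If $d_n=0$, let $v_{n+1}=v_n$. Otherwise, note that $v_nA$ overlaps $B$, so $v_nA\cup B$ is a Jordan set of measure $\mu(B)+d_n$. Hence there is $h$ supported in this set for which $\mu(hv_nA\setminus B)$ is as close as we like to
\[\frac{\mu(A)\,d_n}{\mu(B)+d_n}\leq\frac{d_n}{1+d_n}.\]
With $v_{n+1}=hv_n$ we can thus arrange that $0<d_{n+1}\leq d_n/(1+d_n/2)$.
\end{proof}

\subsection{Groups with small Jordan sets}

\begin{proposition}\label{prop:algebra}
Assume that $G$ is weakly mixing and has Jordan sets of arbitrarily small measure. Let $\JJ$ be the family of sets that are limits of Jordan sets.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item The family $\JJ$ is a $G$-invariant $\sigma$-algebra.
\item Let $(A_i)_{i\leq k}$ and $(B_i)_{i\leq k}$ be two families of disjoint sets in $\JJ$ with $\mu(A_i)=\mu(B_i)$, and let $Q=\bigcup_i(A_i\cup B_i)$. For every $\eps>0$ there is $g\in G$ with $\mu(gA_i\sd B_i)<\eps$ for all $i$ and $\mu(\supp(g)\setminus Q)<\eps$.
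\end{enumerate}
\end{proposition}

\begin{proof}
Clearly $\JJ$ is invariant, is closed under limits and contains $\varnothing$. Given two Jordan sets, by weak mixing there is an arbitrarily small Jordan set overlapping both. By Lemma \ref{le:union}, it follows that $\JJ$ is closed under finite unions, hence under countable unions. For (i) it remains to show that the complement of a Jordan set $B$ belongs to $\JJ$. We will write it approximately as a union of differences of small Jordan sets.

\begin{claim}\label{cl:one}
Let $C_1,C_1',\dots,C_k,C_k'$ be Jordan sets of measure $\delta$. Then the distance from $D=\bigcup_i(C_i\setminus C_i')$ to $\JJ$ is at most $\delta+k\delta^2$.
\end{claim}

\begin{proof}
Let $\eps>0$. By weak mixing, some translate $S$ of $C_1$ overlaps every $C_i'$ and satisfies $\mu(S\cap C_i)<\delta^2+\eps$ for all $i$. Lemma \ref{le:absorb} gives $g_i$ supported in $C_i'\cup S$ with $\mu(g_iC_i'\setminus S)<\eps$. The set $N=S\cup\bigcup_ig_iC_i$ belongs to $\JJ$. Since $g_i$ fixes $C_i\setminus(C_i'\cup S)$ pointwise, we have
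\[D\subseteq N\subseteq D\cup S\cup\bigcup_i g_iC_i'\cup\bigcup_i g_i(C_i\cap S).\]
Therefore $\mu(N\setminus D)\leq\delta+k(\delta^2+2\eps)$.
\end{proof}

\begin{claim}\label{cl:two}
Let $\eta>0$. If $\delta$ is small enough in terms of $B$ and $\eta$, then every Jordan set $C$ of measure $\delta$ has a translate $C'$ such that the distance between $C\setminus C'$ and $C\setminus B$ is at most $3\eta\delta$.
\end{claim}

\begin{proof}
Fix a Jordan set $S_0$ of measure $t<\eta$, and let $\delta<\eta\min(t,\mu(B))$. Since $\delta^2/\mu(B)<\eta\delta$, there is $\sigma\in G_B$ with $\mu(\sigma(C\cap B)\cap C)<\eta\delta$. Next, choose a translate $S$ of $S_0$ that overlaps $\sigma C$ and satisfies $\mu(S\cap C)<\eta\delta$. Then $W=\sigma C\cup S$ is a Jordan set of measure at least $t$. As $\sigma C=(C\setminus B)\cup\sigma(C\cap B)$, the set $C\cap W$ contains $C\setminus B$ and exceeds it by measure at most $2\eta\delta$.

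Finally, since $\delta^2/t<\eta\delta$, there is $\rho\in G_W$ with $\mu(\rho(C\cap W)\cap C)<\eta\delta$. For $C'=\rho C$ we have $C\setminus C'=(C\cap W)\setminus\rho(C\cap W)$, which is within $\eta\delta$ of $C\cap W$.
\end{proof}

Fix $M>0$ and $\eta>0$. Take a Jordan set of small measure $\delta$, and put $k=\lceil M/\delta\rceil$. Choosing translates of it one at a time, each almost independent of the union of the previous ones, we find $C_1,\dots,C_k$ whose union has measure at least $1-2e^{-M}$. Take $C_i'$ from Claim \ref{cl:two}. By the two claims, the distance from $X\setminus B$ to $\JJ$ is at most
\[2e^{-M}+3\eta(M+1)+\delta(M+2).\]
Letting $\delta\to0$, then $\eta\to0$, and then $M\to\infty$, we obtain (i).

We prove (ii) by induction on $k$. Suppose that $g$ works for the first $k-1$ pairs with error $\delta$. Then $gA_k\in\JJ$, it lies in $Q$ up to measure $\delta$, and it meets each of $B_1,\dots,B_{k-1}$ in measure less than $\delta$. Choose Jordan sets $A'$ and $B'$ within $\delta$ of $gA_k$ and $B_k$. We may take them to overlap, by adding to one of them a very small Jordan set overlapping both. Apply Lemma \ref{le:absorb}, with the smaller of the two sets in the role of $A$. This gives $g'$ supported in $A'\cup B'$ with $\mu(g'A'\sd B')<3\delta$. Then $g'g$ works for all $k$ pairs with error $O(\delta)$.
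\end{proof}

\subsection{A Jordan theorem}

For the rest of Section \ref{sec:jordan} we assume that $G$ is countable and weakly mixing, and that $J$ is a Jordan set whose complement $U$ has measure $p>0$. Let $\BB$ be the $\sigma$-algebra generated by the translates of $J$. It has no atoms, since an atom would have a finite orbit, contrary to weak mixing.

\begin{theorem}\label{thm:jordan}
Let $\eps>0$.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item For every $T\in\BB$ of measure $p$ there is $g\in G$ with $\mu(gU\sd T)<\eps$.
\item Let $(T,A_1,\dots,A_k)$ and $(T,B_1,\dots,B_k)$ be two families of disjoint sets in $\BB$ with $\mu(A_i)=\mu(B_i)$. Assume that the union of all these sets has measure at most $p$. Then there is $g\in G$ with $\mu(gA_i\sd B_i)<\eps$ for all $i$ and $\mu(T\cap\supp(g))<\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
We do not know that $G$ has small Jordan sets, so we apply Proposition \ref{prop:algebra} to another group. Let $\Gamma$ be the group of measure preserving transformations $\gamma$ of $U$ such that
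\[\inf_{g\in G}\mu(\{x\in U: gx\neq\gamma x\})=0.\]

\begin{claim}\label{cl:extend}
If $v\in G$ and $vJ$ overlaps $J$, then some $\gamma\in\Gamma$ agrees with $v$ on $U\cap v^{-1}U$.
\end{claim}

\begin{proof}
Apply Lemma \ref{le:absorb} to $vJ$ and $J$, and put $w_n=v_nv$ and $U_n=U\cap w_n^{-1}U$. For $x\in U_n$, the point $w_nx$ lies outside $w_nJ\cup J$, so $w_{n+1}x=w_nx$ and $x\in U_{n+1}$. Moreover $\mu(U\setminus U_n)=\mu(J\setminus w_nJ)=d_n$ tends to $0$. So the restrictions of the $w_n$ to the $U_n$ fit together into a measure preserving injection $\gamma\colon U\to U$. It is onto because the measure is finite.
\end{proof}

\begin{claim}\label{cl:induced}
If $J'\supseteq J$ is a Jordan set of $G$ and $A=J'\setminus J$ has positive measure, then $A$ is a Jordan set of $\Gamma$.
\end{claim}

\begin{proof}
Let $W,W'\subseteq A\times A$ have positive measure. If $v\in G_{J'}$ is close enough to $E_{J'}$ in the weak operator topology, then $(v\times v)W$ overlaps $W'$, and $vJ$ overlaps $J$. Take $\gamma$ from Claim \ref{cl:extend}. It is trivial on $U\setminus A$, and $(\gamma\times\gamma)W$ contains $(v\times v)W\cap W'$. Hence $\Gamma_A$ is ergodic on $A\times A$.
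\end{proof}

We use Claim \ref{cl:induced} three times. First, with $J'=X$ it shows that $\Gamma$ is weakly mixing.

Second, choose $u\in G$ such that $uJ$ overlaps both $J$ and $U$, and apply Lemma \ref{le:absorb} to $uJ$ and $J$. The sets $J'=J\cup v_nuJ$ are Jordan sets of $G$ belonging to $\BB$, and $\mu(J'\setminus J)$ is positive and tends to $0$. So $\Gamma$ has arbitrarily small Jordan sets.

Third, for every $v\in G$ the set $vJ\cap U$ is null or a Jordan set of $\Gamma$. If $vJ$ overlaps $J$, take $J'=J\cup vJ$. If not, then $vJ\subseteq U$ and $G_{vJ}$ restricts to a subgroup of $\Gamma$.

Consequently Proposition \ref{prop:algebra} applies to $\Gamma$, and its $\sigma$-algebra $\JJ$ contains every subset of $U$ that belongs to $\BB$.

To prove (i), let $s=\sup_{g\in G}\mu(gT\cap U)$ and suppose that $s<p$. Fix a Jordan set $J'\in\BB$ containing $J$ such that $A=J'\setminus J$ has measure $a$ with $0<a<p-s$. Let $\delta>0$, and take a translate $T'$ of $T$ with $\mu(T'\cap U)>s-\delta$. Choose $E\subseteq U\setminus T'$ in $\BB$ of measure $a$. By Proposition \ref{prop:algebra}, some $\gamma\in\Gamma$ satisfies $\mu(\gamma E\sd A)<\delta$. Let $g\in G$ agree with $\gamma$ on $U$ outside a set of measure $\delta$, and let $T''=gT'$. Then
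\[\mu(T''\cap(U\setminus A))>s-3\delta\quad\text{and}\quad\mu(T''\cap J')\geq\mu(T''\cap J)\geq p-s.\]
Since $J'$ is a Jordan set, there is $h\in G_{J'}$ with $\mu(hT''\cap A)>a(p-s)-\delta$. This element fixes $U\setminus A$ pointwise, so
\[\mu(hT''\cap U)>s+a(p-s)-4\delta.\]
For small $\delta$ this contradicts the definition of $s$.

For (ii), we use (i) to find $u\in G$ that moves the union of the given sets into $U$, up to an arbitrarily small error. Remove small subsets from the sets $uA_i$ and $uB_i$, so that they lie in $U$ and still have matching measures. Apply Proposition \ref{prop:algebra}(ii) to them, and approximate the resulting $\gamma\in\Gamma$ on $U$ by an element $g'\in G$. Then $g=u^{-1}g'u$ has the required properties.
\end{proof}

\begin{corollary}\label{cor:avoid}
For almost every $x$ and every finite set $P\subseteq Gx$, the translates of $J$ that are disjoint from $P$ cover almost all of $X$.
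\end{corollary}

\begin{proof}
Fix $v_1,\dots,v_k\in G$ and $0<\delta<p$, and let $P(x)=\{v_1x,\dots,v_kx\}$. Take $A\in\BB$ with $k\mu(A)<\delta$, and put $A^*=\bigcup_iv_iA$. Since $\mu(A^*)<p<1$, we can write $A^*$ as the intersection of finitely many sets $T_j\in\BB$ of measure $p$. Approximate these by translates $g_jU$. If the approximation is good enough, then $\bigcap_jg_jU$ has measure less than $\delta$, and it contains $P(x)$ for all $x\in A$ outside a set of arbitrarily small measure. So for almost every $x\in A$, the translates of $J$ avoiding $P(x)$ cover measure at least $1-\delta$. Finitely many such sets $A$ cover $X$, and only countably many choices of $\delta$ and of the $v_i$ are needed.
\end{proof}

\subsection{Elements of small support}

\begin{definition}
Two points are \emph{separated} if some translate of $J$ contains exactly one of them. An element $c\in G$ is \emph{$n$-long} if the points $x,cx,\dots,c^nx$ are pairwise separated for all $x$ in a set of positive measure.
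\end{definition}

Since $G$ is countable, $c$ is $n$-long if and only if there is $B\in\BB$ of positive measure such that $B,cB,\dots,c^nB$ are disjoint. Such elements exist for every $n$: by Theorem \ref{thm:jordan}(ii), we can permute $n+1$ small disjoint sets cyclically, up to a small error.

\begin{proposition}\label{prop:small}
For every $\eps>0$ there are integers $n_0$ and $R$ with the following property. If $n\geq n_0$ and $c$ is $n$-long, then some product of $2^R$ conjugates of $c^{\pm1}$ is $n$-long and has support of measure less than $\eps$.
\end{proposition}

\begin{proof}
Put $\ell=\lceil2/p\rceil$, $\eta=\eps/(4\ell)$, $K=\lceil2/\eta\rceil$ and $n_0=\lceil2/\eta^2\rceil$. We will construct an $n$-long element $c'$, which is a product of two conjugates of $c^{\pm1}$, such that
\begin{equation}\label{eq:shrink}
\mu(\supp(c'))\leq(1-1/\ell)\,\mu(\supp(c))+2\eta.
\end{equation}
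Repeating this $R$ times, where $(1-1/\ell)^R<\eps/2$, proves the proposition.

Let $V=\Fix(c)$. Starting from any $g_0=g\in G$, consider the sequence
\[g_{j+1}=g_j^{-k_j}c^{-1}g_j^{k_j}c,\]
where $1\leq k_j\leq K$ will be chosen in a moment. A point $x$ is fixed by $g_{j+1}$ in each of the following cases:
\begin{enumerate}[nolistsep,label=(\alph*)]
\item $x$ and $cx$ are fixed by $g_j$;
\item $x$ and $g_j^{k_j}x$ belong to $V$.
\end{enumerate}
Let $V_j=V\cap\supp(g_j)$. By (b) we have $V_{j+1}\subseteq V_j\setminus g_j^{-k_j}V_j$. If $\mu(V_j)\geq\eta$, then by the Cauchy--Schwarz inequality two of the sets $V_j,g_jV_j,\dots,g_j^KV_j$ meet in measure at least $\eta^2/2$. So we can choose $k_j$ with $\mu(V_{j+1})\leq\mu(V_j)-\eta^2/2$. If $\mu(V_j)<\eta$, take $k_j=1$. We set $c'=g_n$. Then $\mu(V_n)\leq\eta$, and using (a) we get
\begin{equation}\label{eq:fix}
\Fix(c')\supseteq(V\setminus V_n)\cup\bigcap_{i=0}^nc^{-i}\Fix(g).
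\end{equation}

We now choose $g$ so that it fixes an almost $c$-invariant set. By the Rokhlin lemma, on the factor $\BB$ the transformation $c$ agrees, outside a set of arbitrarily small measure, with a transformation whose orbits are finite. The invariant sets of the latter form a $\sigma$-algebra without atoms. So we can split $X$ into $\ell$ sets in $\BB$ of equal measure that are almost invariant under $c$. One of them, $T$, satisfies
\[\mu(T)\leq p/2,\qquad\mu(T\cap\supp(c))\geq\mu(\supp(c))/\ell,\qquad n(n+1)\mu(cT\sd T)<\eta/3.\]
Choose $B\in\BB$ of positive measure such that $B,cB,\dots,c^nB$ are disjoint and $(n+1)\mu(B)<\min(\eta/3,p/2)$. Let $q>\max(n,K)$ be a prime, and split $B$ into sets $B_t\in\BB$ of equal measure, indexed by $t\in\mathbf{Z}/q\mathbf{Z}$. For any $\delta>0$, Theorem \ref{thm:jordan}(ii) gives $g$ such that, with errors less than $\delta$,
\begin{itemize}[nolistsep]
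\item $g$ fixes $(T\setminus B)\cup cB\cup\dots\cup c^nB$ pointwise,
\item $gB_t=B_{t+1}$ for all $t$.
\end{itemize}
For small $\delta$ we have $\sum_{i=0}^n\mu(c^iT\cap\supp(g))<\eta$. So by \eqref{eq:fix}, the element $c'$ fixes $V\cup T$ outside a set of measure $2\eta$. This gives \eqref{eq:shrink}.

It remains to check that $c'$ is $n$-long. Put $e_j=(-1)^jk_0\cdots k_{j-1}$. We claim that for $j\leq n$, the element $g_j$ fixes $cB\cup\dots\cup c^{n-j}B$ pointwise and agrees with $g^{e_j}$ on $B$. Here we allow an exceptional set of measure $O(\delta)$, with a constant depending only on $n$, $K$ and $q$. The first statement follows from (a). The second follows by induction, because $g$ almost preserves $B$, and $g_{j+1}x=g_j^{-k_j}x$ whenever $g_j$ fixes $cx$.

Thus $c'$ maps $B_t$ to $B_{t+e_n}$ up to $O(\delta)$. Since $q>n$ is a prime that does not divide $e_n$, the element $c'$ is $n$-long when $\delta$ is small.
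\end{proof}

\begin{lemma}\label{le:alt}
Let $m\geq5$, and let $h$ be a $1$-long element with $\mu(\supp(h))\leq\eps\leq1/(10m^2)$. There are conjugates $\sigma_1,\dots,\sigma_{m-1}$ of $h$ such that the following holds for all $x$ in a set of positive measure. The set $P=\{x,\sigma_1x,\dots,\sigma_{m-1}x\}$ has $m$ elements, and for $i\neq j$ the commutator $[\sigma_i,\sigma_j]$ preserves $P$ and acts on it as the $3$-cycle $(x,\sigma_ix,\sigma_jx)$.
\end{lemma}

\begin{proof}
Choose $D\in\BB$ of small positive measure with $hD\cap D=\varnothing$, and let $F_1=hD\cup h^{-1}D$. Outside $D\cup F_1$ we can find disjoint sets in $\BB$, each of measure $(m-2)\mu(F_1)$, that together have measure at least $1/2$. One of them, $F$, satisfies
\[\mu(F\cap\supp(h))\leq2\eps\mu(F)\leq4m\eps\mu(D).\]
Split $F$ into sets $F_2,\dots,F_{m-1}\in\BB$ of measure $\mu(F_1)$. By Theorem \ref{thm:jordan}(ii), there is $u_i\in G$ that interchanges $F_1$ and $F_i$ and preserves $D$ and the other $F_j$, up to an arbitrarily small error. Put $\sigma_i=u_ihu_i^{-1}$. Again up to arbitrarily small errors,
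\[\sigma_i^{\pm1}D\subseteq F_i\quad\text{and}\quad\mu\Big(\supp(\sigma_j)\cap\bigcup_{i\neq j}F_i\Big)\leq4m\eps\mu(D).\]
Summing over $j$ and over the two signs gives at most $8m^2\eps\mu(D)<\mu(D)$. So for $x$ in a subset of $D$ of positive measure, the points $\sigma_i^{\pm1}x$ lie in $F_i$ and are fixed by $\sigma_j$ for all $j\neq i$. Now apply Lemma \ref{le:comm}(ii).
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

We say that a finitely generated group preserving a clopen set $C\subseteq\Omega$ is \emph{mixed on $C$} if it has both a finite and an infinite orbit in $C$. This section is devoted to the following version of Theorem \ref{thm:B}.

\begin{proposition}\label{prop:main}
Let $H\leq\IET(\Lambda)$ be finitely generated, totally minimal on a clopen set $C$ and trivial outside $C$. If the stabilizer of some point of $C$ is not locally finite, then for every $m\geq5$ the group $H$ has an infinite locally finite subgroup that maps onto $\Alt(m)$.
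\end{proposition}

By Theorem \ref{thm:imanishi}(i), an infinite finitely generated subgroup of a stabilizer has an infinite orbit. So the assumption implies that $H$ has a subgroup that is mixed on $C$.

\subsection{Finding a Jordan set}

\begin{lemma}\label{le:wm}
Let $H\leq\IET(\Lambda)$ be finitely generated and totally minimal on a clopen set $C$, and let $L\leq H$ be mixed on $C$. Then $H$ has a finite index subgroup all of whose ergodic measures on $C$ are weakly mixing. Passing to a further finite index subgroup does not change this finite set of measures.
\end{lemma}

\begin{proof}
Let $Z=\Fin(L)\cap C$. Passing to a finite index subgroup of $L$, we may assume that $L$ is trivial on $Z$. By Theorem \ref{thm:imanishi} and Lemma \ref{le:measures}, the group $L$ has a finite number $k$ of ergodic measures on $C\setminus Z$.

Let $\mu$ be an ergodic measure of $H$ on $C$. Suppose that a set $Y$ of positive measure is invariant under a finite index subgroup of $H$. By total minimality, the restriction of $\mu$ to $Y$ has support $C$. Hence
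\begin{equation}\label{eq:both}
\mu(Y\cap Z)>0\quad\text{and}\quad\mu(Y\setminus Z)>0.
\end{equation}
Consider a finite measurable partition of $C$ whose pieces are permuted by $H$. By \eqref{eq:both}, each piece is $L$-invariant and overlaps $C\setminus Z$, so there are at most $k$ pieces. Therefore there is a finest such partition $\mathcal{P}$.

Now let $f_1,\dots,f_d$ be a basis of a finite dimensional $H$-invariant subspace of $L^2(\mu)$. The map $f=(f_1,\dots,f_d)\colon C\to\mathbf{C}^d$ is equivariant for a linear action of $H$. Let $\nu=f_*\mu$, and let $M$ be a linear subspace of minimal dimension with $\nu(M)>0$. Distinct translates of $M$ meet in null sets, so there are finitely many of them, and \eqref{eq:both} holds for $Y=f^{-1}(M)$.

By the first inequality, the vectors of $M$ fixed by $L$ form a subspace of positive measure, so $L$ fixes all of $M$. Hence $f$ is $L$-invariant on $Y$, and it takes essentially at most $k$ values on $Y\setminus Z$. By the second inequality $\nu$ has an atom, and by ergodicity it has finite support. Thus $f$ is constant on the pieces of $\mathcal{P}$.

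Let $H_\mu$ be the kernel of the action of $H$ on $\mathcal{P}$. A finite dimensional $H_\mu$-invariant subspace of $L^2(\mu)$ lies in a finite dimensional $H$-invariant one. So $H_\mu$ is weakly mixing on each piece of $\mathcal{P}$.

Let $H'$ be any finite index subgroup contained in all of the finitely many groups $H_\mu$. An ergodic measure of $H'$ is absolutely continuous with respect to the average of its $H$-translates. It is therefore the normalized restriction of some $\mu$ to a piece of the corresponding partition. This proves both statements.
\end{proof}

We call the measures given by Lemma \ref{le:wm} the \emph{stable measures} of $H$ on $C$.

\begin{lemma}\label{le:pair}
Under the assumptions of Proposition \ref{prop:main}, there are non-empty clopen sets $J\subsetneq X\subseteq C$ and finitely generated subgroups $L\leq G\leq H$ with the following properties.
\begin{enumerate}[nolistsep,label=(\roman*)]
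\item $G$ is minimal on $X$ and trivial outside $X$. Its ergodic measures $\mu_1,\dots,\mu_r$ on $X$ are weakly mixing.
\item $L$ is minimal on $J$ and trivial outside $J$. Its ergodic measures on $J$ are exactly the normalized restrictions of $\mu_1,\dots,\mu_r$, and they are weakly mixing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_0\leq H$ be mixed on $C$. By Theorem \ref{thm:imanishi}(ii), we may assume that $C=Z\sqcup C_1\sqcup\dots\sqcup C_k$, where $L_0$ is trivial on $Z\neq\varnothing$ and totally minimal on each $C_i$. By Lemma \ref{le:wm}, a finite index subgroup of $H$ preserves a weakly mixing measure with support $C$. So there is $u\in H$ such that the image under $u$ of each piece of this partition meets every piece.

Put $L_1=\langle L_0,uL_0u^{-1}\rangle$ and $J_1=C\setminus(Z\cap uZ)$. Then $J_1\neq C$, the group $L_1$ is trivial outside $J_1$, and $L_0$ is mixed on $J_1$. Moreover, $L_1$ is totally minimal on $J_1$. Indeed, a closed set invariant under a finite index subgroup of $L_1$ contains every $C_i$ and every $uC_i$ that it meets.

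Since $L_1$ is again mixed on $C$, we can repeat the construction. We obtain $L_1\leq L_2\leq\cdots$ and $J_1\subsetneq J_2\subsetneq\cdots$ such that $L_n$ is totally minimal on $J_n$ and trivial outside, and $L_{n-1}$ is mixed on $J_n$. Let $r_n$ be the number of stable measures of $L_n$ on $J_n$.

A stable measure of $L_{n+1}$ restricts on $J_n$ to a non-zero combination of stable measures of $L_n$. Distinct stable measures are mutually singular, so no measure occurs in two of these combinations. Hence $r_{n+1}\leq r_n$, and for some $n$ we have equality. For this $n$, normalized restriction is a bijection between the two sets of stable measures. Take $J=J_n$ and $X=J_{n+1}$, and let $G\leq L_{n+1}$ and $L\leq L_n\cap G$ be finite index subgroups as in Lemma \ref{le:wm}.
\end{proof}

\subsection{From small supports to finite subgroups}

\begin{proof}[Proof of Proposition \ref{prop:main}]
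Take $G,L,X,J$ and $\mu_1,\dots,\mu_r$ from Lemma \ref{le:pair}. For each $i$, the set $J$ is a Jordan set of the weakly mixing action $G\acts(X,\mu_i)$, and its complement has positive measure. So the results of Section \ref{sec:jordan} apply. Being $n$-long does not depend on $i$, because the set of points in the definition is open and each $\mu_i$ has support $X$. Put $\mu^*=\sum_i\mu_i/\mu_i(J)$, and fix $\eps>0$ with
\[\eps\leq\frac1{10m^2}\quad\text{and}\quad2\eps\sum_i\frac1{\mu_i(J)}<\frac16.\]

First we find an element whose support is small for all the measures at once. Let $\eps_r=\eps$. For $i=r,r-1,\dots,1$, let $R_i$ be the number given by Proposition \ref{prop:small} for $\mu_i$ and $\eps_i$, and let $\eps_{i-1}=2^{-R_i}\eps_i$. Start with an $n$-long element for a sufficiently large $n$, and apply the proposition for $\mu_1,\dots,\mu_r$ in turn. Each step after the $i$th, say the $j$th, multiplies the $\mu_i$-measure of the support by at most $2^{R_j}$. We end with a $1$-long element $h$ such that $\mu_i(\supp(h))<\eps$ for every $i$.

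Next, apply Lemma \ref{le:alt} and Corollary \ref{cor:avoid} for $\mu_1$. We obtain conjugates $\sigma_1,\dots,\sigma_{m-1}$ of $h$ and a set $P\subseteq X$ of $m$ points with the following properties.
\begin{itemize}[nolistsep]
\item The group $K$ generated by the commutators $[\sigma_i,\sigma_j]$ preserves $P$ and induces $\Alt(P)$ on it.
\item If $u_1,u_2,\dots$ are the elements $u\in G$ with $uJ\cap P=\varnothing$, then the clopen sets $O_n=u_1J\cup\dots\cup u_nJ$ satisfy $\mu_1(O_n)\to1$.
\end{itemize}
All $3$-cycles are conjugate in $\Alt(P)$. So each $3$-cycle $t$ is induced by a $K$-conjugate $w_t$ of $[\sigma_1,\sigma_2]$. By the choice of $\eps$,
\begin{equation}\label{eq:sixth}
\mu^*(\supp(w_t))<1/6.
\end{equation}

Choose $n_1$ such that $O_{n_1}$ is non-empty and meets each of the finitely many minimal components of $K$. For $n\geq n_1$, let
\[K_n=\langle K,\ u_1Lu_1^{-1},\dots,u_nLu_n^{-1}\rangle\quad\text{and}\quad Y_n=\Omega\setminus\Fin(K_n).\]
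The groups $u_jLu_j^{-1}$ fix $P$ pointwise, so $K_n$ preserves $P$ and induces $\Alt(P)$. The set $Y_n$ is clopen, and
\begin{equation}\label{eq:cover}
Y_n=K_nO_n.
\end{equation}
Indeed, the points of $O_n$ have infinite orbits. Conversely, a $K_n$-orbit avoiding $O_n$ is a $K$-orbit. It is not dense in any minimal component of $K$, so it is finite.

\begin{claim}\label{cl:exact}
For $n\geq n_1$, every $3$-cycle of $P$ is induced by an element of $K_n$ that is trivial on $Y_n$.
\end{claim}

\begin{proof}
Let $N$ be the kernel of the action of $K_n$ on $P$. It has finite index, so it is finitely generated. Let $\nu$ be an $N$-invariant probability measure on $Y_n$. By \eqref{eq:cover}, the set $Y_n$ is covered by translates $vJ$ with $vLv^{-1}\leq N$. By Lemma \ref{le:pair}(ii), on each of these translates $\nu$ is a combination of the measures $\mu_i/\mu_i(J)$ with coefficients in $[0,1]$. Hence $\nu\leq\mu^*$.

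By \eqref{eq:sixth} and Lemma \ref{le:average}, for each $3$-cycle $t$ there is a random $N$-conjugate $W_0(t)$ of $w_t$, taking finitely many values, such that
\[\mathbf{P}\big(y\in\supp(W_0(t))\big)\leq1/6\quad\text{for all }y\in Y_n.\]
Since $m\geq5$, each $3$-cycle $t$ is a commutator $[t',t'']$ of two $3$-cycles. Define $W_{k+1}(t)=[W',W'']$, where $W'$ and $W''$ are independent copies of $W_k(t')$ and $W_k(t'')$. Every value of $W_k(t)$ induces $t$ on $P$ and has word length $O(4^k)$ in $K_n$.

Let $\theta_k$ be the supremum of $\mathbf{P}(y\in\supp(W_k(t)))$ over all $t$ and all $y\in Y_n$. By Lemma \ref{le:comm}(i), if $[W',W'']$ moves $y$, then one of three events occurs:
\begin{itemize}[nolistsep]
\item both $W'$ and $W''$ move $y$;
\item $W'$ moves $y$, and $W''$ moves $(W')^{-1}y$;
\item $W''$ moves $y$, and $W'$ moves $(W'')^{-1}y$.
\end{itemize}
By independence and the invariance of $Y_n$, each event has probability at most $\theta_k^2$. So $\theta_{k+1}\leq3\theta_k^2$, which gives $3\theta_k\leq2^{-2^k}$.

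By Lemma \ref{le:growth}(ii), whether $W_k(t)$ is trivial on $Y_n$ can be tested on a fixed set of $2^{O(k)}$ points. The probability that it is not trivial on $Y_n$ is thus at most $2^{O(k)-2^k}$, which is less than $1$ for large $k$.
\end{proof}

Let $F_n$ be the subgroup of elements of $K_n$ that are trivial on $Y_n$. It is normal in $K_n$. It acts faithfully on $\Fin(K_n)$, so it is finite by Theorem \ref{thm:imanishi}(i). By Claim \ref{cl:exact} it maps onto $\Alt(P)$.

The groups $K_n$ increase, so $F_n$ is normalized by $F_{n_1},\dots,F_{n-1}$. Hence the products $F_{n_1}F_{n_1+1}\cdots F_n$ form an increasing sequence of finite groups. Their union $F$ is locally finite and maps onto $\Alt(P)$.

Finally, $F_n$ contains a non-trivial element, and its support is a non-empty clopen subset of $X\setminus O_n$. The $\mu_1$-measure of this support is positive, and it tends to $0$ as $n\to\infty$. Therefore $F$ is infinite.
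\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\Lambda$ with $G\leq\IET(\Lambda)$. By the assumption and Theorem \ref{thm:imanishi}(i), the group $G$ is totally minimal on $\Omega$. Apply Proposition \ref{prop:main} with $C=\Omega$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

A group with several minimal components need not act faithfully on any of them, and torsion in a quotient need not lift. For this reason we work with normal subgroups.

\begin{proposition}\label{prop:normal}
Let $G\leq\IET(\Lambda)$ be finitely generated, totally minimal on a clopen set $C$ and trivial outside $C$. Assume that $G$ has an infinite normal subgroup $M$ without infinite locally finite subgroups. Then $G$ is virtually abelian.
\end{proposition}

\begin{proof}
The group $M$ is not locally finite. So by Theorem \ref{thm:imanishi} it has a finitely generated subgroup $L$ that is totally minimal on a non-empty clopen set $C'\subseteq C$. The $G$-translates of $C'$ cover $C$. Consider the graph on these translates in which two of them are adjacent if they intersect. Its connected components give a $G$-invariant partition of $C$ into open sets. This partition is finite by compactness, so it is trivial by total minimality.

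We can therefore cover $C$ by finitely many translates of $C'$ that span a connected subgraph. Let $H\leq M$ be generated by the corresponding conjugates of $L$. A closed set invariant under a finite index subgroup of $H$ contains each of these translates that it meets. So $H$ is totally minimal on $C$, and so is every finitely generated subgroup of $M$ containing $H$. Applying Proposition \ref{prop:main} to these subgroups, we see that the stabilizer in $M$ of each point of $C$ is locally finite. By the assumption on $M$, it is finite.

We claim that $G$ acts freely on $C$. Suppose that $g\in G$ fixes $x\in C$, and let $S=\{h\in H: hx\in\Fix(g)\}$. For $h\in S$, the element $g^{-1}h^{-1}gh$ belongs to $M$ and fixes $x$, so it takes only finitely many values. Hence $S$ lies in finitely many cosets of the centralizer of $g$ in $H$. On the other hand, $\Fix(g)$ is open and $H$ is minimal on $C$, so finitely many left translates of $S$ cover $H$. Neumann's lemma \cite{Neu54} says that a group cannot be covered by finitely many cosets of subgroups of infinite index. So the centralizer has finite index in $H$. It preserves the non-empty closed set $\Fix(g)\cap C$, which must then be all of $C$. Thus $g=1$.

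By Lemma \ref{le:growth}(i), the group $G$ has polynomial growth. By Gromov's theorem \cite{Gro81} it is virtually nilpotent, so it has a torsion-free nilpotent subgroup of finite index. Finitely generated torsion-free solvable subgroups of $\IET$ are virtually abelian \cite{DFG20}, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $G\leq\IET(\Lambda)$ has no infinite locally finite subgroup. By Theorem \ref{thm:imanishi}(ii), after passing to a finite index subgroup, $G$ is totally minimal on each of its minimal components $C_1,\dots,C_k$ and trivial elsewhere. Let $G_i$ be the group of restrictions to $C_i$, extended by the identity. Let $I_0$ be the set of indices $i$ for which $G_i$ is not virtually abelian. For $I\subseteq I_0$, let $M_I$ be the normal subgroup of elements of $G$ supported in $\bigcup_{i\in I}C_i$.

Suppose that $M_{I_0}$ is infinite. Choose a minimal $I\subseteq I_0$ for which $M_I$ is infinite, and take $i\in I$. The kernel of the restriction map $M_I\to G_i$ is $M_{I\setminus\{i\}}$, which is finite. So the image is an infinite normal subgroup of $G_i$ without infinite locally finite subgroups. By Proposition \ref{prop:normal} the group $G_i$ is virtually abelian, contradicting $i\in I_0$.

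Hence $M_{I_0}$ is finite. The quotient $G/M_{I_0}$ embeds in $\prod_{i\notin I_0}G_i$, so it is virtually abelian. A finitely generated group that is virtually abelian modulo a finite normal subgroup is itself virtually abelian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
One direction is Theorem \ref{thm:A}. Conversely, a finitely generated virtually abelian group embeds in some $(\mathbf{Z}^d)^n\rtimes\mathrm{Sym}(n)$. This group acts faithfully by interval exchanges, rotating and permuting $n$ intervals of equal length. Finitely generated linear groups in characteristic zero are virtually torsion-free by Selberg's lemma, so they have no infinite locally finite subgroups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Suppose that some finite group is not a subquotient of $G\leq\IET$. To prove amenability, we may assume that $G$ is finitely generated, and pass to a finite index subgroup. So we can take $G\leq\prod_iG_i$ as in the proof of Theorem \ref{thm:A}. Every finite group embeds in an alternating group, so by Proposition \ref{prop:main} the stabilizers in $G_i$ of the points of $C_i$ are locally finite, hence amenable. The orbits have polynomial growth, so they carry invariant means. It follows that each $G_i$ is amenable, and so is $G$.

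Finally, a law passes to subquotients. No non-trivial law holds in all finite groups, because free groups are residually finite.
\end{proof}

\end{document}
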